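\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{Complex diffusivity and the analyticity of SLE avoidance probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the probability that chordal SLE$_\kappa$ avoids a given set is a real analytic function of $\kappa$ on the whole interval $(0,8)$. The set can be any finite union of continua in the upper half plane, with no regularity assumed, or a hull meeting the real axis non tangentially. These probabilities determine the law of the trace as a closed set, so the self-touching phase $4<\kappa<8$ is the analytic continuation of the simple phase. We first realize the Virasoro generator of SLE on square integrable functions of marked points, where it generates contractions for all complex $\kappa$ with positive real part. We then prove that, when the trace avoids a continuum, the number of Whitney squares needed to certify this has an exponential tail, at a rate independent of the continuum. As applications, linear identities between avoidance probabilities propagate from any interval of $\kappa$ to $(0,8)$, and the critical and tricritical Potts values are the two sheets of a square root at $q=4$.
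\end{abstract}

\section{Introduction}

Exact results on two dimensional critical systems come in families. In the Coulomb gas \cite{nienhuis} and in conformal field theory (CFT) \cite{bpz}, the number $q$ of Potts states, the loop weight and the central charge are continuous parameters, and analytic continuation in them is an everyday tool. Percolation is reached as $q\to1$ \cite{cardy}. Dense and dilute loops are treated as two branches of one solution. The theory has even been continued to complex central charge \cite{grz,jw}.

\vspace{.3cm}

Stochastic Loewner evolutions (SLE) \cite{schramm} turn these families into a family of random curves, indexed by a diffusivity $\kappa$. Seen from this side, analyticity is far from obvious. The laws for distinct $\kappa$ are mutually singular, and at $\kappa=4$ the curve ceases to be simple \cite{rs}. The law is known to be continuous in $\kappa$ \cite{ks}, and H\"older estimates hold when the curves are driven by the same Brownian motion \cite{jvrw,fty}. Analyticity can be read off the observables for which there is a closed formula, such as the left passage probability of a point \cite{left}. We know of no earlier result giving even differentiability for the probability of avoiding a disc.

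\vspace{.3cm}

Bauer and Bernard \cite{bb1,bb} identified the generator of SLE with an element of the enveloping algebra of the Virasoro algebra. In \cite{bb} they showed that the restriction martingale of \cite{lsw}, attached to a hull $A$, is a CFT partition function. At $\kappa=8/3$ it yields the probability that the trace $\gamma$ avoids $A$. For other values the anomalous factor of the martingale stands in the way, and in general no formula is known for
$$p_A(\kappa)=\PP_\kappa[\gamma\cap A=\emptyset].$$
Our aim is to prove that this function nevertheless has the analyticity that CFT leads one to expect.

A \emph{continuum} is a compact connected set with more than one point. We call a continuum $A\subset\overline{\HH}\setminus\{0\}$ \emph{admissible} if $A\cap\RR$ is finite and, near each $x\in A\cap\RR$, the set $A$ lies in a cone $\{|\re z-x|\le C\im z\}$. Every continuum in the open half plane $\HH$ is admissible.

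\begin{theorem}\label{main}
If $A$ is a finite union of admissible continua, then $p_A$ is real analytic on $(0,8)$. Moreover, for each $m$ there is a complex neighborhood $U_m$ of $(0,8)$ to which $p_A$ extends holomorphically whenever $A$ is a union of $m$ continua contained in $\HH$.
\end{theorem}

The trace avoids a hull exactly when it avoids its outer boundary, so half discs, slits and polygonal hulls away from the origin are covered. By inclusion and exclusion, so is any event prescribing which of finitely many admissible continua are hit. The theorem concerns the trace as a set; we make no claim about the order in which sets are visited. Section~\ref{sec:limits} shows that the interval cannot be enlarged and that hypotheses on $A$ are needed.

\vspace{.3cm}

The proof has two independent halves. The first is soft. The Loewner flow preserves a natural measure on marked points and their conformal radii, and this gives a meaning to SLE with $\re\kappa>0$ as a contraction in $L^2$. An observable involving $n$ suitably smeared points then has a holomorphic extension of size $e^{Cn}$.

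The second half is geometric. Avoiding $A$ involves infinitely many points, but whenever it happens it can be certified by finitely many Whitney squares. We prove that their number has an exponential tail (Theorem~\ref{tail}). So $p_A$ is approximated within $e^{-n}$ on the real axis by holomorphic functions of size $e^{Cn}$, and this forces analyticity.

\vspace{.3cm}

Several ideas are borrowed. Combining a product formula with Vitali's theorem is Nelson's way of continuing the Feynman--Kac formula in the mass \cite{nelson}. Playing exponential tails against exponential bounds in the complex domain is familiar in lattice percolation \cite{kesten,gp}. There the local probabilities are polynomials in the parameter, and the first half of our proof supplies a substitute for that fact. The iteration of moments in section~\ref{sec:clock} follows Khas'minskii \cite{khas}, and Lemma~\ref{steer} is a uniform version of a standard support argument, see \cite{mw}. Analyticity of a different kind, that of the Brownian intersection exponents in their argument, was proved in \cite{lswan}.

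\section{(Chordal) stochastic Loewner evolution}

We fix notations and collect the facts we need; see \cite{lawler,rs} for background. Let $W_t=\sqrt\kappa B_t$ and $\partial_tg_t=2/(g_t-W_t)$, $g_0(z)=z$. The map $g_t$ uniformizes $\HH_t$, the unbounded component of $\HH\setminus\gamma[0,t]$. We put $Z_t=g_t-W_t$. For $\kappa<8$, a given point of $\overline\HH\setminus\{0\}$ is almost surely not on $\gamma$ \cite{rs}.

We write $d$ for the hyperbolic distance in $\HH$, of curvature $-1$. Hyperbolic distances in $\HH_t$ are those between images under $Z_t$. They increase with $t$, by the Schwarz lemma. Let $S(z)=\im z/|z|$. The functions $\log S$, $\log|z|$ and $\log\im z$ are $1$-Lipschitz for $d$, and $d(z,i|z|)\le\log(2/S(z))$.

The conformal radius is $\Upsilon_t(z)=2\im Z_t(z)/|Z_t'(z)|$, with $\Upsilon_t=0$ off $\HH_t$. If $\dist_t(z)$ is the Euclidean distance from $z$ to $\mathbb{C}\setminus\HH_t$, Koebe's theorem gives $\dist_t\le\Upsilon_t\le4\dist_t$. For a fixed point, with $S=S(Z_t)$ and $\theta=\arg Z_t$,
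\begin{equation}\label{flow}
d\log\im Z_t=-\frac{2\,dt}{|Z_t|^2},\qquad d\log\Upsilon_t=-\frac{4S^2dt}{|Z_t|^2},
\end{equation}
and Ito's formula gives, with $\beta_a=a+1-8/\kappa$,
\begin{equation}\label{ito}
dS^a=a\sqrt\kappa\,\frac{S^a\cos\theta}{|Z_t|}\,dB_t+\frac{a\kappa}{2}\big(\beta_a-(\beta_a+1)S^2\big)\frac{S^a\,dt}{|Z_t|^2}.
\end{equation}
We measure the growth between two times by
$$\rho(s,t)=\max\Big(\sqrt{t-s},\ \sup_{s\le u\le t}|W_u-W_s|\Big).$$
By \cite[\S3.4 and \S4.1]{lawler},
\begin{equation}\label{move}
\HH\setminus\HH_t\subset\{|z|\le4\rho(0,t)\},\qquad |Z_t(z)-Z_s(z)|\le13\rho(s,t)\quad(z\in\HH_t).
\end{equation}

For a continuum $A\subset\HH$, let $E_A=\{\gamma\cap A=\emptyset\}$, and let $\zeta\le\infty$ be the first time at which $A\not\subset\HH_t$. If $\zeta$ is finite, then at that time $A$ is either hit, or swallowed as a whole and never hit afterwards.

\vspace{.3cm}

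Analyticity is local, so we fix $\kappa_0\in(0,8)$. We choose $b\in(0,1)$ with $b<8/\kappa_0-1$, and $a\in(1,2)$ with $a\ne8/\kappa_0-1$. We then choose a compact interval $I\subset(0,8)$ centered at $\kappa_0$ on which $\beta_b<0$ and $\beta_a\neq0$. All probabilistic estimates are uniform in $\kappa\in I$. Positive constants $c,C,\dots$ depend only on $I$ unless we say otherwise.

The next two lemmas are proved in Appendices~\ref{app:A} and~\ref{app:B}.

\begin{lemma}\label{onept}
Let $z\in\HH$.

(i) The probability that $\gamma$ meets the closed disc of center $z$ and radius $\im z/10$ is at most $CS(z)^b$.

(ii) There is a constant $C_1$ with the following property. Let $\nu\ge\max(1,d(z,i))$ and $\delta=e^{-C_1\nu}$. Let $\sigma$ be the first multiple of $\delta$ at which $z\in\HH_\sigma$ and $S(Z_\sigma(z))\le e^{-\nu}$. With probability at least $1-Ce^{-\nu}$, one has $\sigma\le e^{C_1\nu}$ and $d(Z_\sigma(z),i)\le C_1\nu$.
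\end{lemma}

\begin{lemma}\label{steer}
For each $D>0$ there are $p>0$ and $L\ge1$, depending only on $D$ and $I$, with the following property. Let $A\subset\HH$ be a continuum of hyperbolic diameter at least $1$ with $d(i,A)\le D$. With probability at least $p$, the trace hits $A$ at a time $\tau$ with $\rho(0,\tau)\le L$, and $d(i,Z_t(A))\le L$ for all $t<\zeta$.
\end{lemma}

\section{Connection with conformal field theory}

In \cite{bb} the map $Z_t$ is implemented in highest weight modules by an operator $G_t$ satisfying
$$G_t^{-1}dG_t=\Big(-2L_{-2}+\frac\kappa2L_{-1}^2\Big)dt+L_{-1}dW_t .$$
Formally, then, $\EE[G_t]=\exp t(-2L_{-2}+\frac\kappa2L_{-1}^2)$. In a fixed module, the matrix elements between finite excitations are polynomials in $\kappa$. But they are polynomials in the coefficients of $Z_t$ at infinity before averaging, and this gives little control on whether a set has been touched.

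We use other representations, in which $L_{-1}$ and $L_{-2}$ are both \emph{anti-Hermitian}. The generator is then an anti-Hermitian operator plus $\kappa$ times a negative one, and it should generate contractions as long as $\re\kappa>0$. The next section makes this precise at the level of finite transformations, so that no question of domains arises.

\section{Loewner evolution with complex $\kappa$}

A \emph{marked point} is a pair $(z,R)\in\HH\times(0,\infty)$. It evolves into
$$\big(Z_t(z),\ R\,\Upsilon_t(z)/\Upsilon_0(z)\big).$$
Several marked points, moved by the same $W$, form a Markov process $X_t$. We kill it when one of the points leaves $\HH_t$. We give each marked point the measure
$$d\mu=R\,dR\ \frac{dx\,dy}{y^2},\qquad z=x+iy,$$
and also write $\mu$ for the product measure. Let $P^\kappa_tF(X_0)=\EE_\kappa[F(X_t);\,X\text{ alive at time }t]$.

\begin{proposition}\label{contr}
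For any number of marked points and any $t>0$, the map $\kappa\mapsto P_t^\kappa$ extends to a holomorphic function on $\{\re\kappa>0\}$ with values in the contractions of $L^2(\mu)$.
\end{proposition}

\begin{proof}
Let $g$ map a subdomain of $\HH$ conformally onto $\HH$, and put $\lambda=\im g(z)/(|g'(z)|\im z)$. The map $(z,R)\mapsto(g(z),\lambda R)$ multiplies $R\,dR$ by $\lambda^2$ and hyperbolic area by $\lambda^{-2}$, so it preserves $\mu$. Hence each driving function acts on $L^2(\mu)$ by an isometry, and $P^\kappa_t$ is a contraction for real $\kappa>0$.

Let $V_s$ be the isometry given by the zero driving function during time $s$. Simultaneous real translations of all the points form a unitary group $e^{isT}$, with $T$ self-adjoint. The operator
$$P^{\kappa,n}_t=\big(V_{t/n}\,e^{-\kappa tT^2/2n}\big)^n$$
is a contraction, holomorphic in $\kappa$, for $\re\kappa>0$. For real $\kappa$ it is the transition operator obtained on replacing $W$ by the step function which agrees with it at the multiples of $t/n$.

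These step functions converge uniformly to $W$. If $X$ is alive at time $t$, the approximate states $X^n_t$ therefore converge to $X_t$. Conversely, suppose that $X_t^n$ stays in a compact set along a subsequence. Imaginary parts decrease along the flow, so they are bounded below on $[0,t]$, uniformly along the subsequence. The Loewner equation then passes to the limit, and $X$ is alive at time $t$. Thus $\langle f,P_t^{\kappa,n}F\rangle\to\langle f,P^\kappa_tF\rangle$ for real $\kappa$ and continuous compactly supported $f,F$.

These matrix elements are bounded by $\|f\|\|F\|$ on $\{\re\kappa>0\}$. By Vitali's theorem they converge there to holomorphic functions. The limits define a bounded, weakly holomorphic, hence holomorphic, family of contractions.
\end{proof}

The bound does not depend on the time or on the number of points. This is what we shall exploit.

\section{Finite certificates of avoidance}\label{sec:forest}

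Tile $\HH$ by the closed \emph{base squares}
$$[k\ell,(k+1)\ell]\times[j\ell,(j+1)\ell],\qquad\ell\in16^{\mathbb Z},\quad k\in\mathbb Z,\quad1\le j\le15.$$
They form generation $0$. Cut each square into $256$ equal children, and so on. The side of a square $Q$ is $\ell(Q)$.

Fix a continuum $A\subset\HH$. From now on we consider only squares that meet $A$. We measure the complexity of $A$ by
$$\|A\|=1+\#\{\text{base squares meeting }A\}+\max_{z\in A}d(z,i)+\log^+\frac1{\operatorname{diam}A},$$
where the diameter is hyperbolic.

Give each square a \emph{mark} $z_Q\in Q$ and a factor $u_Q\in[1,2]$. These choices are arbitrary until section~\ref{sec:proof}. Put $R_t(Q)=u_Q\Upsilon_t(z_Q)$, so that
$$\dist_t(z_Q)\le R_t(Q)\le8\dist_t(z_Q).$$
Call $Q$ \emph{clear} at time $t$ if $R_t(Q)>1000\,\ell(Q)$, and \emph{blocked} otherwise. Base squares are blocked, and a blocked square stays blocked. A \emph{leaf} is a clear square whose parent is blocked.

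Let $\ell=\ell(Q)$. The parent $P$ of $Q$ has Euclidean diameter less than $23\ell$, which gives the following properties.

\begin{itemize}
\item[(a)] If $Q$ is blocked, so is $P$. Indeed $R_t(P)\le8\cdot1023\,\ell<1000\,\ell(P)$.

\item[(b)] If $Q$ is clear, the disc of center $z_Q$ and radius $125\ell$ lies in $\HH_t$. So in the hyperbolic metric of $\HH_t$, all of $Q$ is within $1/20$ of $z_Q$, and all of $P$ is within $1/2$.

\item[(c)] A leaf satisfies $1000\,\ell<R_t(Q)\le2\cdot10^5\,\ell$. By Koebe's distortion theorem, the number of marks of leaves in a hyperbolic disc of $\HH_t$ is therefore bounded in terms of its radius.

\item[(d)] If $P$ becomes blocked at a time $t\in(0,\zeta)$, its children satisfy $R_t(Q)\ge1500\,\ell$. To see this, note that the open disc given by (b) for $P$ misses $\gamma[0,t]$ and meets $A\subset\HH_t$. So $z_P\in\HH_t$, and $R_t(P)=16000\,\ell$ by continuity. Then $\dist_t(z_Q)\ge(2000-23)\ell$.
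\end{itemize}

Let $\cN_t$ consist of the blocked squares and the leaves. By (a) it is a forest rooted at the base squares. Its cardinality $N_t$ increases with $t$. Squares of generation $3$ are clear at time $0$, so $N_0\le C\|A\|$.

If $t<\zeta$, all small enough squares are clear and $N_t$ is finite. Conversely, if $N_t$ is finite, the leaves cover $A$, and so $t<\zeta$ by (b). In that case, since $A$ is connected, the graph in which intersecting leaves are neighbors is connected.

Thus a finite forest certifies that $A$ has not been reached. The key fact is that a small certificate is almost always enough.

\begin{theorem}\label{tail}
There are constants $C_0,C$ such that for every continuum $A\subset\HH$, every choice of marks and factors, and every $n\ge\|A\|$,
$$\PP\Big[E_A,\ \sup_{t<\zeta}N_t>C_0n\Big]\le Ce^{-n}.$$
\end{theorem}

\section{Counting near misses}

Each close approach to $A$ carries a definite risk of hitting it. But approaches at different scales are nested and share their risk, so they cannot be treated as successive trials. In addition, squares can become blocked while they are seen from the tip at a small angle, where the risk is slight. We deal with these two difficulties in turn.

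\subsection{The clock}\label{sec:clock}

For $t<\zeta$ let $d_t(r)=d(ir,Z_t(A))$. Given $D_0>0$, define
$$\Gamma_t=\int_0^tds\int_0^\infty\one\{d_s(r)\le D_0\}\,\frac{dr}{r^3}.$$
This clock runs at rate about $r^{-2}$ when $A$ comes near the geodesic from the tip to infinity at scale $r$. In this subsection constants may also depend on $D_0$.

\begin{proposition}\label{clock}
For every continuum $A\subset\HH$ and every $n\ge\|A\|$, one has $\PP[E_A,\ \Gamma_\zeta>Cn]\le Ce^{-n}$.
\end{proposition}

\begin{proof}
Suppose first that $A$ has hyperbolic diameter at least $1$. The same is then true of $Z_t(A)$. Let $p,L$ be given by Lemma~\ref{steer} for $D_0$, put $D=L+1$, and define
$$\phi_t(r)=\max(D-d_t(r),0),\qquad\Phi_t(r)=\int_r^\infty\phi_t(s)\frac{ds}s .$$
The finite number $\Phi_t(0)$ counts the scales at which $A$ is in the way. Points within distance $D$ of $ir$ have imaginary part at least $re^{-D}$. So (\ref{move}) gives
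\begin{equation}\label{stab}
|\phi_t(r)-\phi_s(r)|+|\Phi_t(r)-\Phi_s(r)|\le C\rho(s,t)/r .
\end{equation}
When $\zeta<\infty$, it follows that $\phi_t(r)$ and $\Phi_t(r)$ have limits at $t=\zeta$ for $r>0$, and these still satisfy (\ref{stab}).

\vspace{.2cm}

\emph{Step 1: passing many scales is unlikely.} Let $T_r$ be the first time at which $\rho(0,t)=r$. We claim that
\begin{equation}\label{cross}
\PP\big[\gamma[0,T_r]\cap A=\emptyset\big]\le Ce^{-c_1(\Phi_0(0)-\Phi_0(r))}.
\end{equation}
Let $p',L'$ be given by Lemma~\ref{steer} for $D+1$, and let $\Lambda$ be a large constant. The set of $s<r$ with $\phi_0(s)>0$ has logarithmic measure at least $(\Phi_0(0)-\Phi_0(r))/D$. So it contains points $s_1<\dots<s_k\le r/\Lambda$ with
$$s_{j+1}\ge\Lambda^2s_j,\qquad k\ge c\,(\Phi_0(0)-\Phi_0(r))-C.$$
Suppose that $A$ has not been hit at time $t=T_{s_j/\Lambda}$. By (\ref{move}), if $\Lambda$ is large, $A$ has not been swallowed either, and $d_t(s_j)\le D+1$. By Lemma~\ref{steer} and scaling, $A$ is then hit before $T_{\Lambda s_j}$ with conditional probability at least $p'$, provided $\Lambda>L'+1$. These $k$ time intervals do not overlap, so the left side of (\ref{cross}) is at most $(1-p')^k$. This proves the claim.

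Put $\lambda=c_1/2$ and $V_t=e^{-\lambda\Phi_t(0)}$. Letting $r\to\infty$ in (\ref{cross}) and using the Markov property, we get
\begin{equation}\label{surv}
\PP[E_A\mid\mathcal F_t]\le CV_t\qquad\text{on }\{t<\zeta\}.
\end{equation}

\vspace{.2cm}

\emph{Step 2: a first moment.} We claim that
\begin{equation}\label{first}
\EE\int_0^\zeta V_t\,d\Gamma_t\le CV_0 .
\end{equation}
The idea is to count the approaches backwards from the time $\zeta$. Let $G(t,r)$ be the event
$$\{t<\zeta<\infty,\quad\rho(t,\zeta)\le Lr,\quad\phi_\zeta(r)\ge1\}.$$
By Lemma~\ref{steer} and the choice of $D$, it has conditional probability at least $p$ given $\mathcal F_t$ on $\{t<\zeta,\ d_t(r)\le D_0\}$. So the left side of (\ref{first}) is at most
$$\frac1p\,\EE\iint V_t\,\one_{G(t,r)}\,dt\,\frac{dr}{r^3}.$$
Suppose that $\zeta<\infty$, and put $\varrho=\rho(0,\zeta)$. We bound the double integral pathwise.

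Consider first $r\le\varrho$. On $G(t,r)$ we have $\zeta-t\le L^2r^2$, and $\Phi_t(0)\ge\Phi_t(r)\ge\Phi_\zeta(r)-C$ by (\ref{stab}). Since $r\partial_r\Phi_\zeta=-\phi_\zeta$, these values of $r$ contribute at most
$$C\int_0^\varrho\phi_\zeta(r)e^{-\lambda\Phi_\zeta(r)}\frac{dr}r\le\frac C\lambda\,e^{-\lambda\Phi_\zeta(\varrho)}\le C'e^{-\lambda\Phi_0(\varrho)}.$$
For $r>\varrho$ we use $t\le\zeta\le\varrho^2$ and $\Phi_t(0)\ge\Phi_t(\varrho)\ge\Phi_0(\varrho)-C$. These values also contribute at most $Ce^{-\lambda\Phi_0(\varrho)}$.

If $\varrho>r$, then $\gamma[0,T_r]$ misses $A$. So (\ref{cross}) gives
$$\PP[\zeta<\infty,\ \Phi_0(0)-\Phi_0(\varrho)>h]\le Ce^{-c_1h}.$$
As $\lambda<c_1$, we obtain $\EE[e^{-\lambda\Phi_0(\varrho)};\zeta<\infty]\le CV_0$. This proves (\ref{first}).

\vspace{.2cm}

\emph{Step 3: all moments.} Use (\ref{surv}) at the last time, then (\ref{first}) and the Markov property $k$ times:
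$$\frac1{k!}\EE[\Gamma_\zeta^k;E_A]\le C\,\EE\int_{t_1<\dots<t_k<\zeta}V_{t_k}\,d\Gamma_{t_1}\cdots d\Gamma_{t_k}\le C^{k+1}.$$
Hence $\EE[e^{c\Gamma_\zeta};E_A]\le C$, which gives the proposition in this case.

\vspace{.2cm}

\emph{Step 4: small sets.} Let $h_t$ be the hyperbolic diameter of $Z_t(A)$, suppose $h_0<1$, and fix $z\in A$. As long as $h_t\le1$, the inequality $d_t(r)\le D_0$ forces $d(ir,Z_t(z))\le D_0+1$. So
$$d\Gamma_t\le CS^2|Z_t|^{-2}dt=-\tfrac C4\,d\log\Upsilon_t(z).$$
During the same period, by Koebe's theorem, $h_t\Upsilon_t(z)$ is comparable to the Euclidean diameter of $A$, which is constant. Therefore $\Gamma_t\le C(1+\log(1/h_0))\le C\|A\|$ until $h_t$ reaches $1$. If this happens before $\zeta$, we apply Step~3 at that stopping time.
\end{proof}

\subsection{From the clock to the squares}

We now prove Theorem~\ref{tail}. For $t<\zeta$ write $Z_Q=Z_t(z_Q)$ and $S_Q=S(Z_Q)$, and put
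$$Y^{(\alpha)}_t=\int_0^t\sum_{\text{leaves }Q}\frac{S_Q^\alpha}{|Z_Q|^2}\,ds .$$
By (d) and (\ref{flow}), a square which becomes a leaf at a positive time must contribute at least $\frac14\log\frac32$ to $Y^{(2)}$ before it is blocked. Each square that gets blocked adds at most $256$ squares to the forest. Hence
\begin{equation}\label{NY}
N_t\le C\big(N_0+Y_t^{(2)}\big).
\end{equation}

Next we integrate (\ref{ito}) for each square over the part of $[0,t]$ during which it is a leaf, and we sum over squares. The increments of $S_Q^a$ add up to at most $N_t$ in absolute value. The drift terms add up to
$$\frac{a\kappa}2\Big(\beta_aY^{(a)}_t-(\beta_a+1)Y_t^{(a+2)}\Big).$$
Call $M_t$ the sum of the stochastic integrals; it is a continuous local martingale on $[0,\zeta)$. Now $|\beta_a|$ is bounded below on $I$, and $Y^{(a+2)}\le Y^{(2)}$. Together with (\ref{NY}) this gives
\begin{equation}\label{Ya}
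Y^{(a)}_t\le C\big(N_0+|M_t|+Y_t^{(2)}\big).
\end{equation}

Let $\varepsilon\in(0,1)$ and $D_0=\log(2/\varepsilon)+2$. Leaves with $S_Q<\varepsilon$ contribute at most $\varepsilon^{2-a}Y^{(a)}$ to $Y^{(2)}$. If $S_Q\ge\varepsilon$, then for all $r\in[|Z_Q|,e|Z_Q|]$ we have $d(ir,Z_Q)\le D_0-1$, and so $d_t(r)\le D_0$ by (b). By (c), a given $r$ arises in this way from at most $C_\varepsilon$ leaves. Therefore
$$Y^{(2)}_t\le\varepsilon^{2-a}Y_t^{(a)}+C_\varepsilon\Gamma_t .$$
The constant in (\ref{Ya}) does not depend on $\varepsilon$, and $a<2$. So we can fix $\varepsilon$, and with it $D_0$, small enough to obtain
\begin{equation}\label{Yb}
Y_t^{(a)}\le C_2\big(N_0+\Gamma_t+|M_t|\big).
\end{equation}

It remains to control $M$, and here we use $a>1$. Let $w_j$ be the sum of $S_Q^a$ over the leaves with $2^j\le|Z_Q|<2^{j+1}$. By (c), $w_j$ is at most a constant times the integral of $S^a$, for hyperbolic area, over a slightly larger half annulus. Thus
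$$w_j\le C\int_0^\pi\sin^{a-2}\theta\,d\theta\le C'.$$
It follows that
$$\frac{d\langle M\rangle_t}{dt}\le C\Big(\sum_jw_j2^{-j}\Big)^2\le2C\sum_jw_j2^{-j}\sum_{k\ge j}w_k2^{-k}\le C''\sum_jw_j4^{-j},$$
so $\langle M\rangle\le CY^{(a)}$. By the exponential martingale inequality, outside an event of probability $2e^{-n}$,
$$|M_t|\le\frac{Y_t^{(a)}}{2C_2}+Cn\qquad\text{for all }t<\zeta .$$
Then (\ref{Yb}), (\ref{NY}) and $Y^{(2)}\le Y^{(a)}$ give $N_t\le C(N_0+\Gamma_t+n)$. Theorem~\ref{tail} now follows from Proposition~\ref{clock}. \hfill$\square$

\section{Analyticity of the avoidance probabilities}\label{sec:proof}

We turn to the proof of Theorem~\ref{main}. Until section~\ref{sec:bdry}, $A$ is the union of $m$ continua $A_1,\dots,A_m$ in $\HH$, and $\|A\|=\max_j\|A_j\|$. Constants may now depend on $m$, but not on $A$.

\subsection{The approximating events}

Each $A_j$ has its own squares, its own forest $\cN^j_t$ of size $N^j_t$, and its own time $\zeta_j$. We now take all marks and factors to be random, independent of each other and of $W$. The mark $z_Q$ is uniform in $Q$, and $u_Q$ has density $2u/3$ on $[1,2]$. With this choice the marked point $(z_Q,R_0(Q))$ has density
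\begin{equation}\label{dens}
\frac1{6\ell(Q)^2}\,\one\{z\in Q,\ 2\im z\le R\le4\im z\}
\end{equation}
with respect to $\mu$.

Let $n\ge\|A\|$ be an integer. Put $N=\lceil C_0n\rceil$ and $\nu=C_3n$, where $C_3$ is a large constant fixed below. For each $j$ choose a square $Q_j^*$ of generation $N$ meeting $A_j$, and call its mark $z_j^*$ the \emph{witness}. Whenever $N^j_t\le N$, the square $Q_j^*$ is strictly contained in a leaf.

Let $\sigma_j$ be the time given by Lemma~\ref{onept}(ii) for $z_j^*$; the lemma applies if $C_3$ is large. Let $G_n$ be the event that for every $j$,
$$\sigma_j\le e^{C_1\nu},\qquad d\big(Z_{\sigma_j}(z_j^*),i\big)\le C_1\nu,\qquad N^j_{\sigma_j}\le N .$$
We put $F_n(\kappa)=\PP_\kappa[G_n]$.

\subsection{The error for real $\kappa$}

We claim that
\begin{equation}\label{real}
|F_n(\kappa)-p_A(\kappa)|\le Ce^{-n},\qquad\kappa\in I .
\end{equation}

Suppose that $\gamma$ avoids $A$. By Theorem~\ref{tail} and Lemma~\ref{onept}(ii), outside an event of probability $Ce^{-n}$, the first two conditions of $G_n$ hold and $N^j_t\le N$ for all $t<\zeta_j$. It remains to see that $\sigma_j<\zeta_j$. If $\zeta_j$ is finite, the forest is constant just before $\zeta_j$. By (b), the leaf containing $Q_j^*$ is then disjoint from $\gamma[0,\zeta_j]$, so it is swallowed together with $A_j$. Since $z_j^*\in\HH_{\sigma_j}$, we get $\sigma_j<\zeta_j$, and $G_n$ holds.

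Conversely, suppose that $\sigma_j<\infty$ and $N^j_{\sigma_j}\le N$. Then $A_j$ has not been hit at time $\sigma_j$. The leaves form a connected graph, so by (b) their marks are within hyperbolic distance $N$ of the witness. Hence $S_Q\le e^{N-\nu}$ for each leaf. Again by (b), $Z_{\sigma_j}(A_j)$ is covered by the discs of center $Z_Q$ and radius $\im Z_Q/10$. By Lemma~\ref{onept}(i), the conditional probability that $A_j$ is hit later is at most $CNe^{b(N-\nu)}$. We fix $C_3$ so large that this is at most $Ce^{-n}$. This proves (\ref{real}).

\subsection{The bound for complex $\kappa$}

We claim that $F_n$ extends holomorphically to the right half plane, with
\begin{equation}\label{complex}
|F_n(\kappa)|\le e^{Cn},\qquad\re\kappa>0 .
\end{equation}

Split $G_n$ according to the values $\sigma_j=k_j\delta$ and $\cN^j_{\sigma_j}=\cN^j$. A forest is determined by saying, in depth first order, which of its squares are leaves. So there are at most $2^{N+1}$ choices for each $\cN^j$, and at most $e^{Cn}$ pieces in all. It suffices to prove (\ref{complex}) for one piece.

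By (a), the equality $\cN^j_t=\cN^j$ holds exactly when the leaves of $\cN^j$ are clear and their parents are blocked. Let $\mathcal S_j$ consist of these leaves, their parents and $Q^*_j$. It has at most $N+1$ elements, and we follow only their marked points $(Z_Q,R_Q)$. On our piece, by (b), none of them has left $\HH_t$ by time $\sigma_j$. At that time they lie in the set $\Omega_j$ defined by the following conditions:

\begin{itemize}
\item $1000\,\ell(Q)<R_Q\le2\cdot10^5\,\ell(Q)$ for leaves, and $R_Q\le1000\,\ell(Q)$ for their parents;

\item for $Q=Q^*_j$: $S(Z_Q)\le e^{-\nu}$, $d(Z_Q,i)\le C_1\nu$ and $R_Q\le64\cdot16^N\ell(Q)$;

\item $d(Z_Q,Z_{Q'})\le1$ if $Q$ is a leaf and $Q'$ is a leaf meeting it, or its parent, or the square $Q_j^*$ when $Q_j^*\subset Q$.
\end{itemize}

The last conditions link all of $\mathcal S_j$ into a connected graph. We compute $\mu(\Omega_j)$ by integrating along a spanning tree rooted at the witness. The position of the witness ranges over a hyperbolic area $e^{Cn}$, and every other position over a hyperbolic disc of radius $1$. Each $R_Q$ contributes $C\ell(Q)^2$, with one extra factor $e^{Cn}$ for the witness. Hence
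$$\mu(\Omega_j)\le e^{Cn}\prod_{Q\in\mathcal S_j}\ell(Q)^2 .$$
Let $\Omega=\prod_j\Omega_j$, and let $f$ be the product of the densities (\ref{dens}) over all the squares of all the $\mathcal S_j$. Then $\|f\|^2=\prod(6\ell(Q)^2)^{-1}$. The sides of the squares cancel, and
\begin{equation}\label{norms}
\|f\|\,\|\one_\Omega\|\le e^{Cn}.
\end{equation}

We freeze the marked points of $\mathcal S_j$ at time $k_j\delta$. Let $J_l=\{j:k_j>l\}$ and $k=\max_jk_j$. Let $\Pi_l$ be the operator $P^\kappa_\delta$ acting on the points of the $\mathcal S_j$ with $j\in J_l$, and as the identity on the others. Let $\chi_l$ be multiplication by the indicator that $S>e^{-\nu}$ for all the witnesses with $j\in J_l$. By the Markov property, the probability of our piece is exactly
$$\big\langle f,\ \chi_0\Pi_0\,\chi_1\Pi_1\cdots\chi_{k-1}\Pi_{k-1}\,\one_\Omega\big\rangle .$$
By Proposition~\ref{contr}, every factor is a contraction, holomorphic in $\re\kappa>0$. So (\ref{norms}) gives (\ref{complex}).

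\subsection{Interpolation}

\begin{lemma}\label{interp}
Let $\Delta$ be an open disc with real center. Let $F_n$, $n\ge n_0$, be holomorphic on $\Delta$, with $|F_n|\le Be^{Cn}$ on $\Delta$ and $|F_n-p|\le Be^{-cn}$ on $\Delta\cap\RR$. Then $p$ extends holomorphically to a concentric disc $\Delta'$ depending only on $\Delta,c,C$. The extension is bounded by $B'e^{Cn_0}$, where $B'$ depends only on $B,c,C$.
\end{lemma}

\begin{proof}
Let $\omega(\kappa)$ be the harmonic measure of the real diameter in the half disc containing $\kappa$. The maximum principle for $\log|F_{n+1}-F_n|$ gives
$$|F_{n+1}-F_n|\le2Be^C\exp\big(n(C(1-\omega)-c\,\omega)\big).$$
On a small concentric disc $\omega$ is so close to $1$ that the exponent is at most $-cn/2$. We sum over $n$.
\end{proof}

Apply the lemma to (\ref{real}) and (\ref{complex}), on the disc with diameter $I$. We find a disc $\Delta'$ centered at $\kappa_0$, depending on $m$ but not on $A$, to which $p_A$ extends holomorphically, with
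\begin{equation}\label{quant}
|p_A(\kappa)|\le e^{C\|A\|},\qquad\kappa\in\Delta'.
\end{equation}
Two such discs that meet do so along a real interval as well, so the extensions agree. The union of these discs over $\kappa_0\in(0,8)$ is the neighborhood $U_m$.

\subsection{Sets attached to the real axis}\label{sec:bdry}

Now let $A$ be a union of $m$ admissible continua, and let constants depend on $A$. Let $A^n$ be its image under
$$z\mapsto\re z+i\max(\im z,e^{-n}).$$
For large $n$ this is a union of $m$ continua in $\HH$. A cone meets boundedly many base squares of each size, so $\|A^n\|\le Cn$. By (\ref{quant}), $|p_{A^n}|\le e^{Cn}$ on $\Delta'$.

The sets $A$ and $A^n$ differ only inside the triangles
$$\{|\re z-x|\le C\im z,\ \im z\le e^{-n}\},\qquad x\in A\cap\RR .$$
The vertex $x$ is almost surely not hit. The part of a triangle between heights $e^{-k-1}$ and $e^{-k}$ is covered by boundedly many of the discs of Lemma~\ref{onept}(i). Since $x\ne0$, their centers satisfy $S\le Ce^{-k}$. Summing over $k\ge n$ gives $|p_A-p_{A^n}|\le Ce^{-bn}$ on $I$. A second use of Lemma~\ref{interp} shows that $p_A$ is analytic at $\kappa_0$. This completes the proof of Theorem~\ref{main}. \hfill$\square$

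\section{Applications}

\subsection{From simple to self-touching curves}

The events $E_A$, with $A$ a finite union of closed discs in $\HH$, are stable under intersection and determine the law of the closed set $\gamma\cap\HH$. So the laws for $\kappa$ in any set with an accumulation point in $(0,8)$ determine the laws for all $\kappa\in(0,8)$. Likewise, a linear relation between avoidance probabilities, with coefficients analytic on $(0,8)$, holds throughout $(0,8)$ as soon as it holds on such a set.

As an illustration, let $A'$ be the image of $A$ under $z\mapsto-1/z$. Zhan's reversibility theorem \cite{zhan} gives $p_A=p_{A'}$ for $\kappa\le4$. By Theorem~\ref{main} the same holds for $\kappa<8$, so the range of SLE$_\kappa$ is reversible for $4<\kappa<8$. This conclusion is not new: Miller and Sheffield \cite{ms} proved it, for the curve itself, using the Gaussian free field.

\subsection{The two branches of the Potts model}

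The Coulomb gas associates to $\kappa$ the number of states $q=4\cos^2(4\pi/\kappa)$. The critical branch is $4\le\kappa<8$ and the tricritical branch is $8/3<\kappa\le4$. By Theorem~\ref{main}, $p_A$ is analytic in $q\in(0,4)$ on each branch. In particular its expansions around percolation ($\kappa=6$) and in the loop weight around self-avoiding walk ($\kappa=8/3$) converge.

The function $w=2\sin(4\pi/\kappa)$ is a local coordinate at $\kappa=4$, and $w^2=4-q$. Splitting $p_A$ into its even and odd parts in $w$, we get
$$p_A=p_A^{+}(q)\pm\sqrt{4-q}\ p_A^{-}(q),$$
with $p_A^{+}$ and $p_A^-$ holomorphic near $q=4$. The upper sign gives the critical value and the lower sign the tricritical one. The odd part cannot vanish for all $A$, since the traces on the two branches have different dimensions \cite{beffara}. For $q$ slightly above $4$ the two values become complex conjugates. For these observables, this is the analytic structure underlying the complex Potts CFT of \cite{grz}.

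\subsection{Limits of the theorem}\label{sec:limits}

For $\kappa\ge8$ the trace fills the half plane and $p_A=0$. So $p_A$ is not analytic at $8$ unless it vanishes identically.

Some condition on the contact with the real axis is needed. For $A=[1,2]$, one has $p_A=1$ when $\kappa\le4$ and $p_A<1$ when $\kappa>4$.

Connectedness cannot simply be dropped either. Let $A\subset\HH$ be a self-similar Cantor set of dimension $1-\kappa_1/8$, with $0<\kappa_1<8$. The one and two point estimates of \cite{beffara}, used in the usual first and second moment arguments, give $p_A=1$ for $\kappa<\kappa_1$ and $p_A<1$ for $\kappa_1<\kappa<8$. So every point of $(0,8)$ is a singularity for some compact set, while by Theorem~\ref{main} none is for a continuum in $\HH$.

\appendix

\section{Proof of Lemma \ref{onept}}\label{app:A}

Since $\beta_b<0$ on $I$, the drift of $S^b$ in (\ref{ito}) is at most $-cS^b|Z_t|^{-2}$. All integrals below stop when $z$ is swallowed.

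(i) The bound on the drift gives
$$\EE\int S^2|Z_t|^{-2}dt\le\EE\int S^b|Z_t|^{-2}dt\le CS(z)^b .$$
If $\gamma$ meets the disc, it does so no later than the swallowing time of $z$. Then $\Upsilon_t(z)$ falls from $2\im z$ to at most $\frac25\im z$. By (\ref{flow}) the first integral is at least $\frac14\log5$, and Markov's inequality concludes.

(ii) Let $s_t=\int_0^t|Z_u|^{-2}du$. Then $S^be^{cs_t}$ is a positive supermartingale. Let $\sigma'\le\infty$ be the first time at which $S\le e^{-\nu}/2$ or $z$ is swallowed. For a large constant $C'$,
$$\PP[s_{\sigma'}>C'\nu]\le(2e^{\nu})^be^{-cC'\nu}\le2e^{-\nu}.$$
Outside this event, (\ref{flow}) gives, up to time $\sigma'$,
$$y_*:=e^{-(1+2C')\nu}\le\im Z_t\le e^\nu,\qquad|Z_t|\le2e^{2\nu}.$$
So $\sigma'=\int|Z_t|^2ds_t\le4C'\nu e^{4\nu}$, and $z$ is not swallowed at time $\sigma'$.

If $C_1$ is large, then $\rho(\sigma',\sigma'+\delta)\le y_*/1000$ outside a further event of probability $Ce^{-\nu}$. By (\ref{move}), during $[\sigma',\sigma'+\delta]$ the point is not swallowed, $Z_t$ moves by at most $y_*/50$, and $S\le e^{-\nu}$. This interval contains a multiple of $\delta$, so $\sigma\le\sigma'+\delta$. Finally $\im Z_\sigma\ge y_*/2$ and $|Z_\sigma|\le3e^{2\nu}$. Both assertions follow for $C_1$ large. \hfill$\square$

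\section{Proof of Lemma \ref{steer}}\label{app:B}

Write $B(z,r)$ for closed Euclidean discs. Choose $r>0$ so that, whenever $d(i,z)\le D$, the disc $B(z,3r)$ lies in $\HH$ and has hyperbolic diameter less than $1$. The continuum $A$ contains such a point $z$ and is not contained in $B(z,r)$. So it has a subcontinuum $A'\subset B(z,r)$ containing $z$ and a point $z'$ with $|z-z'|=r$. The possible pairs $(z,z')$ form a compact set. It is therefore enough to treat the pairs within $r/10$ of a fixed pair $(z_0,z_0')$.

Take a smooth simple arc $\eta$ from $0$ into $\HH$ that crosses $B(z_0,2r)$ once, along the perpendicular bisector of $[z_0,z_0']$, and ends outside $B(z_0,3r)$. Let $w$ be its driving function, defined on $[0,T]$. Fix a small $\varepsilon<r/10$. Consider a path from $0$ that stays within $\varepsilon$ of $\eta$ and comes within $\varepsilon$ of its endpoint. It must cross $B(z_0,3r/2)$ inside a thin strip around the bisector. So it separates $z$ from $z'$ in that disc, and it meets $A'$.

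Pick a point $v\notin\eta$ within $\varepsilon/8$ of the endpoint of $\eta$. For the driving function $w$, consider the Loewner trajectories of $v$ and of all points of $\overline\HH$ at distance at least $\varepsilon$ from $\eta$. They stay uniformly away from $w$ on $[0,T]$. By Gronwall's lemma, there is $\varepsilon'>0$ such that $\sup_{[0,T]}|W-w|\le\varepsilon'$ has the following consequences:

\begin{itemize}
\item none of these points is hit or swallowed by time $T$, so $\gamma[0,T]$ stays within $\varepsilon$ of $\eta$;

\item $Z_t(z)$ stays in a fixed compact subset of $\HH$ for $t\le T$;

\item $\Upsilon_T(v)\le3\varepsilon/4$, since its value for $w$ is at most $\varepsilon/2$; so $\gamma[0,T]$ comes within $\varepsilon$ of the endpoint of $\eta$.
\end{itemize}

Thus $\gamma$ hits $A$ by time $T$, while $\rho(0,T)$ and $d(i,Z_t(z))$ are bounded by a constant $L$. The probability that $\sup_{[0,T]}|W-w|\le\varepsilon'$ is bounded below uniformly in $\kappa\in I$, because Wiener measure has full support and $I$ is compact. \hfill$\square$

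\end{document}
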